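\documentclass[12pt,oneside]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dist}{dist}

\title[Eigenfunction bounds on integrable manifolds]{A power saving in H\"ormander's $L^\infty$ bound on analytic manifolds with integrable geodesic flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a closed real-analytic surface whose geodesic flow has a nonconstant analytic first integral, we improve H\"ormander's $L^\infty$ bound by a power of the frequency, for all eigenfunctions, away from the self-focal points. These points are finite in number unless the flow is periodic, and there are none on the torus. In higher dimensions the same holds off a proper analytic subset, provided that the frequency vector of the invariant tori is nowhere locally constant. This proves, in the analytic category, the improvement predicted by Bourgain. We assume neither quantum integrability nor any condition on the singularities of the integrals.
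\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setup}
Let $(M,g)$ be a closed connected real-analytic Riemannian manifold of dimension $n\geq2$, and put $m:=n-1$. Let $\Delta\geq0$ be the Laplacian, and let $(e_j)$ be an orthonormal basis of $L^2(M)$ with $\Delta e_j=\lambda_j^2e_j$. We study the quantity
\[
\Pi_{\lambda,\eta}(x):=\sum_{|\lambda_j-\lambda|\leq\eta}|e_j(x)|^2,\qquad \lambda\geq1,\quad 0\leq\eta\leq1 .
\]
It is the maximum of $|u(x)|^2$ over the $L^2$-normalized functions $u$ with frequencies in $[\lambda-\eta,\lambda+\eta]$. H\"ormander's estimate \cite{Hor68} is $\Pi_{\lambda,1}(x)\leq C\lambda^{n-1}$. In particular, $\|e_j\|_{L^\infty}\leq C\lambda_j^{(n-1)/2}$ for $\lambda_j\geq1$.

Let $Y:=S^*M$. We write $\alpha$ for the Liouville $1$-form on $Y$, $(\varphi_t)_{t\in\R}$ for the geodesic flow, and $X$ for its generator. The flow is \emph{analytically integrable} if there is a real-analytic map
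\[
F=(F_1,\dots,F_m):Y\to\R^m
\]
which is a submersion at some point, and whose components, extended to $T^*M\setminus0$ with homogeneity one, Poisson commute with each other and with $|\xi|_g$. On a surface, this only means that the flow preserves a nonconstant analytic function on $Y$.

We call \emph{regular torus} a connected component of $F^{-1}(f)$, where $f$ is a regular value. By the Liouville--Arnold theorem, the flow on a regular torus reads $\theta\mapsto\theta+t\omega$ in angle coordinates $\theta\in\R^n/\Z^n$. The \emph{frequency vector} $\omega$ is a real homology class, so its values on neighbouring tori can be compared.

In the unpublished preprint \cite{Bou93}, Bourgain predicted that eigenfunctions on a generic integrable manifold are $\mc O(\lambda^{(n-1)/2-\eps})$ on a generic part of the manifold, for some $\eps>0$. We follow here the accounts in \cite{Cha25,CC25}, where the prediction is proved for certain surfaces of revolution and for the disk. Our aim is to prove it for analytic systems, with explicit conditions in place of both uses of the word ``generic''.

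\subsection{Integrable surfaces}
A point $x\in M$ is \emph{self-focal} if all unit-speed geodesics issued from $x$ return to $x$ at a common time $\ell>0$. The flow is \emph{periodic} if $\varphi_\ell=\mathrm{id}$ for some $\ell>0$, in which case every point is self-focal. We use the convention $d(x,\emptyset)=1$.

\begin{theorem}[Power saving on integrable surfaces]\label{theorem:surfaces}
Let $n=2$, and assume that the geodesic flow is analytically integrable and not periodic. Then the set $Z$ of self-focal points is finite, and it is empty unless $M$ is a sphere or a projective plane. There exist $\delta,A,C>0$ such that for all $x\notin Z$, $\lambda\geq1$ and $0\leq\eta\leq1$:
\begin{equation}\label{equation:surfaces}
\Pi_{\lambda,\eta}(x)\leq C\left(\eta+\lambda^{-\delta}d(x,Z)^{-A}\right)\lambda .
\end{equation}
In particular, $\|e_j\|_{L^\infty(K)}=\mc O(\lambda_j^{1/2-\delta/2})$ for every compact set $K\subset M\setminus Z$. On the torus and on the Klein bottle, one may take $K=M$.
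\end{theorem}

The theorem covers all analytic surfaces of revolution and Liouville surfaces whose flow is not periodic, including triaxial ellipsoids. By the local Weyl law \cite{Hor68}, the term $\eta\lambda$ has the optimal size.

Neither exclusion can be omitted. If the flow is periodic, the $\lambda_j$ cluster in intervals of length $\mc O(1/\lambda)$ around an arithmetic progression \cite{Wei77}, so no estimate of the form \eqref{equation:surfaces} can hold. At self-focal points, eigenfunctions reach the size $\lambda^{1/2}$ at the poles of a sphere of revolution, and $\lambda^{1/2}(\log\lambda)^{-1/2}$ at the umbilics of an ellipsoid (see the discussion following \cite[Theorem 2]{GT20}). Analyticity cannot simply be dropped either. A smooth torus of revolution may contain an equatorial band of the round sphere, and spherical harmonics concentrated in this band give quasimodes of infinite order and of size $\lambda^{1/2}$.

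The closest earlier results concern spheres of revolution with a single equator. Chabert \cite{Cha25} proved $\Pi_{\lambda,\eta}\lesssim\eta\lambda$ for $\eta\geq\lambda^{-1/32}$ away from the poles, for an open class of such metrics. Chabert and Colin de Verdi\`ere \cite{CC25} obtained the eigenfunction bound $\lambda^{1/2-1/12}$ for generic ones, away from the poles and the equator. Both works use an operator commuting with $\Delta$. They allow smooth metrics and give explicit exponents, whereas our $\delta$ depends on the system and is not explicit.

For \emph{joint} eigenfunctions of a quantum integrable system, stronger bounds are known under nondegeneracy conditions \cite{GT20,Tac19,WX26}, but they do not apply to arbitrary eigenfunctions. Geodesic beams give logarithmic improvements for arbitrary eigenfunctions \cite{CG21}. Work in preparation on polynomial improvements for integrable flows is mentioned in \cite{GT20}; we are not aware that it has appeared.

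\subsection{Higher dimensions}
In general we impose the following condition:
\begin{equation}\label{equation:H}\tag{H}
\text{there is no nonempty open family of regular tori on which $\omega$ is constant.}
\end{equation}
It is implied by each of the usual nondegeneracy conditions of KAM theory. Let $J(x,\xi)\geq0$ be the absolute value of the Jacobian at $\xi$ of the map $F:S_x^*M\to\R^m$, and set
\begin{equation}\label{equation:kappa}
\kappa(x):=\max_{\xi\in S^*_xM}J(x,\xi),\qquad Z_F:=\{x\in M~:~\kappa(x)=0\}.
\end{equation}

\begin{theorem}[Power saving in all dimensions]\label{theorem:general}
Assume that the geodesic flow is analytically integrable and satisfies \eqref{equation:H}. Then $Z_F$ is a proper analytic subset of $M$, and there exist $\delta,C>0$ such that for all $x\notin Z_F$, $\lambda\geq1$ and $0\leq\eta\leq1$:
\begin{equation}\label{equation:general}
\Pi_{\lambda,\eta}(x)\leq C\left(\eta+\frac{\lambda^{-\delta}}{\kappa(x)}\right)\lambda^{n-1}.
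\end{equation}
\end{theorem}

To deduce Theorem \ref{theorem:surfaces}, we show that on a surface with nonperiodic flow, \eqref{equation:H} always holds and $Z_F$ is the set of self-focal points. We do not know whether \eqref{equation:H} can fail for a nonperiodic flow when $n\geq3$.

The proof of Theorem \ref{theorem:general} has an analytic part and a dynamical part. The analytic part bounds $|u(x)|$ by the mass of $u$ near the geodesics through $x$, and this mass by a time average. It is a quantitative form of the non-recurrence arguments of \cite{STZ11,Gal19,CG21}. Localized $L^2$ mass is used to bound $L^\infty$ norms in \cite{Sog16}, and it is combined with equidistribution at a polynomial rate in \cite{CL26}. Propagation for polynomial times under a polynomial bound on $d\varphi_t$ goes back to Volovoy \cite{Vol90}; see also \cite{Ivr98}, where a small set of trajectories is discarded, and \cite{BR02} for integrable systems.

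The difficulty lies in the dynamical part. An integrable flow typically has hyperbolic closed orbits, so $d\varphi_t$ grows exponentially. To gain a power of $\lambda$, we may only discard a polynomially small set of tori, and we must control those which are polynomially close to an arbitrary singular fibre. We obtain this control from the theorem of Comte, Lion and Rolin \cite{CLR00}, which implies that the action variables are polynomials in subanalytic functions and their logarithms. We never have to study the geodesic loops at $x$. Indeed, a torus crosses $S_x^*M$ transversally at a bounded number of points, so an orbit which often returns near $x$ has to be almost periodic. This observation makes the estimate uniform in $x$.

\subsection{Global $L^p$ bounds}
When $Z_F$ is empty, \eqref{equation:general} holds on all of $M$ with $\kappa$ bounded below. Interpolation with Sogge's estimate \cite{Sog88} at $p_c:=2(n+1)/(n-1)$ then gives the first assertion below. The second is proved in \S\ref{ssection:liouville}.

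\begin{corollary}\label{corollary:lp}
If $Z_F=\emptyset$ in Theorem \ref{theorem:general}, then for $p_c\leq p\leq\infty$ and $\lambda_j\geq1$:
\[
\|e_j\|_{L^p(M)}\leq C\lambda_j^{\frac{n-1}2-\frac np-\frac\delta2\left(1-\frac{p_c}p\right)}.
\]
This applies to every Liouville metric $(U_1(x_1)+\dots+U_n(x_n))(dx_1^2+\dots+dx_n^2)$ on $\R^n/\Z^n$, where the $U_i$ are positive analytic periodic functions.
\end{corollary}

\subsection{Organization of the paper}
Section \ref{section:preliminaries} collects the tools from subanalytic geometry, integrable systems and semiclassical analysis. The analytic part of the argument, which is valid on any closed manifold, is in \S\ref{section:averages}. The dynamical part is in \S\ref{section:dynamics}. We combine them in \S\ref{section:proof}, where we also treat the case of surfaces.

\section{Preliminaries}\label{section:preliminaries}

We embed $M$ and $Y$ analytically in Euclidean spaces and give $Y$ the induced metric. The letters $c,C$ denote positive constants which may change from line to line, and $|E|$ is the measure of a set $E$.

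\subsection{Subanalytic and constructible functions}
By \emph{subanalytic} we mean globally subanalytic. A function is \emph{constructible} if it is a finite sum of finite products of subanalytic functions and of logarithms of positive subanalytic functions. We use the following facts; the first three can be found in \cite{DM96}.

\begin{enumerate}[label=(F\arabic*)]
\item A set defined by a first-order formula from subanalytic sets and functions is subanalytic. Such a set has a finite partition into subanalytic analytic submanifolds. A subanalytic function on an open set is analytic off a relatively closed subanalytic null set. A subanalytic function of $\tau>0$ which tends to $0$ with $\tau$ is $\mc O(\tau^c)$.
\item In a family of sets defined by a first-order formula from constructible functions, the number of connected components is bounded independently of the parameters. So is the length, if the sets have dimension at most one and lie in a fixed ball.
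\item (Hardt's theorem.) The target of a continuous subanalytic map has a finite subanalytic partition such that, over each piece, the map is subanalytically homeomorphic to the projection of a product.
\item If $b(f,s)$ is subanalytic, and integrable in $s$ for every $f$, then $\int b(f,s)\dd s$ is constructible \cite{CLR00,CM11}.
\item In a subanalytic family of subsets of a fixed ball of $\R^m$, or of the sphere $\mathbb S^m$, the measure of a set is at most $C$ times its inradius $\rho$. Indeed, the set lies within distance $\rho$ of its boundary, which is covered by $C\rho^{1-m}$ balls of radius $\rho$ \cite[Chapter 5]{YC04}.
\end{enumerate}

\begin{lemma}\label{lemma:shrinking}
Let $(E_\tau)_{0<\tau<1}$ be a subanalytic family of subsets of a ball of $\R^m$, increasing with $\tau$, whose intersection is null. Then $|E_\tau|\leq C\tau^c$.
\end{lemma}

\begin{proof}
The measure of $E_\tau$ tends to $0$ with $\tau$, hence so does its inradius. Apply (F1) and (F5).
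\end{proof}

Let $U\subset\R^m$ be a bounded connected open subanalytic set. We denote by $\mc A(U)$ the algebra generated by the analytic subanalytic functions on $U$ and the logarithms of the positive ones. It is stable under differentiation. If $G$ ranges over a finite-dimensional subspace of $\mc A(U)$, then uniformly in $G$ and $\sigma>0$:
\begin{equation}\label{equation:slice}
\left|\{f\in U~:~|G(f)|\leq\sigma,\ |\partial_lG(f)|\geq\sigma^{1/2}\}\right|\leq C\sigma^{1/2}.
\end{equation}
Indeed, by (F2) this set meets each line parallel to the $l$-th axis in a bounded number of intervals, and each of them has length at most $2\sigma^{1/2}$.

\begin{lemma}\label{lemma:sublevel}
Let $W\in\mc A(U)$ be nonzero. For $0<\tau<1$, one has $\tau\leq|W|\leq1/\tau$ outside a set of measure at most $C\tau^c$.
\end{lemma}

\begin{proof}
For a subanalytic function, the upper bound follows from Lemma \ref{lemma:shrinking}. It extends to $\mc A(U)$ because $|\log b|\leq b+1/b$.

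For the lower bound, let $\mc K$ be the field of fractions of the ring of analytic subanalytic functions on $U$. Write $W$ as a polynomial over $\mc K$ in logarithms $L_1,\dots,L_k$, and note that $\partial_lL_i\in\mc K$. The $\mc K$-span $\mc V$ of the derivatives $\partial^\beta W$ is stable under differentiation, and its elements are represented by polynomials in the $L_i$ over $\mc K$.

Among the polynomials representing nonzero elements of $\mc V$, choose a monic one whose leading monomial is minimal for the graded lexicographic order. The first derivatives of the corresponding function are represented by polynomials involving only smaller monomials, so they vanish. This function is therefore a nonzero constant, and we obtain an identity
\[
1=\sum_{|\beta|\leq q}b_\beta\,\partial^\beta W,\qquad b_\beta\in\mc K .
\]

Set $\tau_j:=\tau^{2^{-j}}$. Outside a set of measure $C\tau^c$, we have $\sum|b_\beta|<1/\tau_q$, and so $|\partial^\beta W|>\tau_q\geq\tau_{|\beta|}$ for some $|\beta|\leq q$. Consider such a point at which $|W|\leq\tau=\tau_0$, and take $\beta$ of minimal length with $|\partial^\beta W|>\tau_{|\beta|}$. Then $\partial^\beta=\partial_l\partial^{\beta'}$ for some $l$ and $\beta'$. The point belongs to the set \eqref{equation:slice} with $G=\partial^{\beta'}W$ and $\sigma=\tau_{|\beta'|}$. These finitely many sets have total measure at most $C\tau_q$.
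\end{proof}

\subsection{Regular tori}\label{ssection:tori}
Assume that the flow is analytically integrable. Put $F_0:=1$ and $X_0:=X$, and let $X_1,\dots,X_m$ be the restrictions to $Y$ of the Hamiltonian fields of the homogeneous extensions of the $F_i$. These fields commute, are tangent to the fibres of $F$, and satisfy on $Y$
\[
\alpha(X_i)=F_i,\qquad \iota_{X_i}d\alpha=-dF_i\qquad(0\leq i\leq m).
\]
Let $D:=|dF_1\wedge\dots\wedge dF_m|$. On $\{D>0\}$, let $V_1,\dots,V_m$ be the vector fields orthogonal to the fibres such that $V_lF_i=\delta_{li}$. They satisfy $|V_l|\leq C/D$, and $D^2V_l$ extends smoothly to $Y$. Define $1$-forms by $\nu_0:=\alpha$ and $\nu_l:=\iota_{V_l}d\alpha$. Then
\begin{equation}\label{equation:duality}
\nu_0(X_i)=F_i,\qquad \nu_l(X_i)=\delta_{li}\qquad(0\leq i\leq m,\ 1\leq l\leq m).
\end{equation}
In particular, $(X_0,\dots,X_m,V_1,\dots,V_m)$ is a frame on $\{D>0\}$. The components of a smooth vector field in this frame are found by applying the $dF_l$ and then the $\nu_l$. Hence they are polynomials in $D^{-2}$ with coefficients in $C^\infty(Y)$.

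Choose a basis $\gamma_1,\dots,\gamma_n$ of the integral homology of a regular torus and transport it to the neighbouring tori. Let $\theta$ be the dual angle coordinates, in which the $X_i$ are constant. The \emph{actions} are $I_j(f):=\oint_{\gamma_j}\alpha$. Let $P(f)$ be the $n\times n$ matrix with rows $I,\partial_1I,\dots,\partial_mI$.

\begin{lemma}\label{lemma:angles}
The matrix $P$ is invertible. On each of these tori, $d\theta=P^{-1}\nu$ and $P\omega=(1,0,\dots,0)^\top$. If the direction of $\omega$ is constant on a connected open set of values $f$, then $\omega$ is constant there.
\end{lemma}

\begin{proof}
By \eqref{equation:duality}, the restrictions of $\nu_0,\dots,\nu_m$ to the torus are independent and have constant coefficients in the coordinates $\theta$. These coefficients are their periods. The periods of $\nu_0$ are the $I_j$, and by Cartan's formula those of $\nu_l$ are the $\partial_lI_j$. Thus $\nu=P\,d\theta$, and evaluating on $X$ gives the formula for $P\omega$. If $\omega=\mu(f)\omega_0$, then $\omega_0\cdot\partial_lI=0$ for all $l$, so $1/\mu=\omega_0\cdot I$ is constant.
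\end{proof}

\begin{lemma}\label{lemma:pieces}
There are finitely many continuous families $(\T_f)_{f\in U}$ of regular tori, each with a continuous homology basis, such that:
\begin{enumerate}[label=\emph{(\roman*)}]
\item $U$ is a bounded connected open subanalytic set, and $I_1,\dots,I_n\in\mc A(U)$;
\item for almost every $f\in\R^m$, every component of $F^{-1}(f)$ is one of the $\T_f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply (F3) to $F$, and discard the critical values and the boundaries of the pieces. Over each remaining piece, choose subanalytic loops forming a homology basis in each component of one fibre, and transport them by the trivialization. This gives continuous subanalytic families of loops $\gamma_j(f,\cdot)$. Each loop has finite length and is $C^1$ off a finite set, so
\[
I_j(f)=\int_0^1\alpha\big(\partial_s\gamma_j(f,s)\big)\dd s .
\]
By (F4), $I_j$ is constructible. We remove a closed subanalytic null set, outside of which all the subanalytic functions in its expression are analytic, and pass to connected components.
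\end{proof}

We next describe how the tori meet the cotangent spheres.

\begin{lemma}\label{lemma:fibres}
The set $Z_F$ is a proper analytic subset of $M$. There are constants $c,C,N_0$ such that for all $x\in M$, $f\in\R^m$ and $0<\tau<1$:
\begin{gather}
\kappa(x)\,\big|\{\xi\in S_x^*M~:~J(x,\xi)\leq\tau\}\big|\leq C\tau^c,\label{equation:jacobian}\\
\#\{\xi\in S_x^*M~:~F(x,\xi)=f,\ J(x,\xi)\neq0\}\leq N_0.\label{equation:count}
\end{gather}
\end{lemma}

\begin{proof}
The set $Z_F$ is the zero set of the analytic function $x\mapsto\int_{S^*_xM}J^2$. Suppose that $Z_F=M$. By Sard's theorem there is a regular torus $\T$. As $J\equiv0$, the projection $\pi:\T\to M$ has maximal rank $r<n$. Near a point of rank $r$, it is a submersion onto an $r$-dimensional submanifold $M'$. The form $\alpha|_{\T}$ is closed and vanishes on the fibres of $\pi$, so locally it equals $\pi^*d\phi$ for a function $\phi$ on $M'$. A piece of $\T$ is then contained, hence open, in the $n$-dimensional manifold
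\[
\{(x,\xi)~:~x\in M',\ \xi|_{T_xM'}=d\phi(x)\}.
\]
So it contains a line segment of some $T^*_xM$, which is impossible on the unit sphere.

Let $\rho(x,\tau)$ be the inradius of the set in \eqref{equation:jacobian}. The function $\tau\mapsto\sup_x\kappa(x)\rho(x,\tau)$ is subanalytic. It tends to $0$ with $\tau$: otherwise, compactness would give a point $x$ with $\kappa(x)>0$ such that the analytic function $J(x,\cdot)^2$ vanishes on an open subset of $S^*_xM$. Now \eqref{equation:jacobian} follows from (F1) and (F5). Finally, the points counted in \eqref{equation:count} are isolated, so (F2) bounds their number.
\end{proof}

\subsection{Semiclassical calculus}
Let $h:=1/\lambda$, and fix a semiclassical quantization $\Op_h$ on $M$. We extend $X$ and $\varphi_t$ to $T^*M\setminus0$ as the Hamiltonian field and flow of $|\xi|_g$. There is an integer $N$ such that, for all smooth $b$ supported in $\{1/2\leq|\xi|_g\leq2\}$, the following bounds hold in operator norm on $L^2$:
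\begin{align}
\|\Op_h(b)\|&\leq C\big(\sup|b|+h^{1/2}\|b\|_{C^N}\big),\label{equation:norm}\\
\|\Op_h(b)\Op_h(b)^*-\Op_h(|b|^2)\|&\leq Ch\|b\|_{C^N}^2,\label{equation:product}\\
\|i[\sqrt\Delta,\Op_h(b)]-\Op_h(Xb)\|&\leq Ch\|b\|_{C^N}.\label{equation:commutator}
\end{align}
See \cite[Chapters 4, 5 and 14]{Zwo12}. The remainders involve only finitely many derivatives of $b$, as one sees from the proofs or from the uniform boundedness principle.

We also need the parametrix of \cite[Lemma 5.1.3]{Sog17}; see also \cite[Theorem 4]{BGT07}. Fix $t_0\in(0,1)$ smaller than the injectivity radius. There is a Schwartz function $\chi$, with $|\chi|\geq1/2$ on $[-1,1]$, such that $(\chi(\sqrt\Delta-\lambda)v)(x)=\langle v,\psi_x\rangle_{L^2}$ and
\begin{equation}\label{equation:parametrix}
\psi_x=\lambda^{m/2}A_\lambda(x,\cdot)\,e^{i\lambda d(x,\cdot)}+\mc O_{L^2}(1)
\end{equation}
uniformly in $x$. Here the functions $A_\lambda$ are bounded in $C^\infty(M\times M)$ and supported in a fixed compact subset of $\{0<d(x,y)<t_0\}$.

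\section{Bounding the spectral function by time averages}\label{section:averages}

In this section, $(M,g)$ is any smooth closed manifold. For $a\in C^\infty(Y)$ and $S\geq1$, put
\[
\langle a\rangle_S:=\frac1S\int_0^Sa\circ\varphi_t\dd t,\qquad \mc N:=1+\sup_{0\leq t\leq S}\|a\circ\varphi_t\|_{C^N}.
\]

\begin{proposition}\label{proposition:averages}
If $N$ is large enough, there is $C>0$ such that for all $x\in M$, all $\lambda,S\geq1$ and all smooth $a:Y\to[0,1]$:
\[
\Pi_{\lambda,1/S}(x)\leq C\lambda^{m}\left(\int_{S^*_xM}\int_0^{t_0}\big(1-a(\varphi_t(x,\xi))\big)\dd t\dd\xi+\sup_Y\langle a\rangle_S+\lambda^{-1/2}S\mc N^2\right).
\]
\end{proposition}

\begin{proof}
Let $u$ have norm one and frequencies in $[\lambda-1/S,\lambda+1/S]$. The function $\mu(s):=S^{-1}\int_0^Se^{-its}\dd t$ satisfies $|\mu(s)|\geq1/2$ for $|s|\leq1/S$. We can therefore write $u=\chi(\sqrt\Delta-\lambda)v$, where
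\[
v=\frac1S\int_0^Se^{it\lambda}U(t)w\dd t,\qquad U(t):=e^{-it\sqrt\Delta},\qquad \|v\|\leq\|w\|\leq4 .
\]
Fix $\chi_0\in C_c^\infty((1/2,2))$ with $0\leq\chi_0\leq1$ and $\chi_0(1)=1$. Extend $a$ with homogeneity zero, and let $Q:=\Op_h(\chi_0(|\xi|_g)a)$. Then
\begin{equation}\label{equation:split}
|u(x)|\leq\|v\|\,\|(1-Q)\psi_x\|+\|Q^*v\|\,\|\psi_x\|,\qquad \|\psi_x\|\leq C\lambda^{m/2}.
\end{equation}

\emph{Step 1. The part of $\psi_x$ missed by $Q$.} By stationary phase, uniformly in $x$,
\[
Q\big(A_\lambda(x,\cdot)e^{i\lambda d(x,\cdot)}\big)(y)=a\big(y,\partial_yd(x,y)\big)A_\lambda(x,y)e^{i\lambda d(x,y)}+\mc O_{L^2}(h\|a\|_{C^N}).
\]
If $y$ has geodesic polar coordinates $(t,\xi)$ around $x$, then $(y,\partial_yd(x,y))=\varphi_t(x,\xi)$. Using \eqref{equation:norm} on the remainder in \eqref{equation:parametrix}, and $m\geq1$, we obtain
\[
\|(1-Q)\psi_x\|^2\leq C\lambda^m\left(\int_{S^*_xM}\int_0^{t_0}(1-a\circ\varphi_t)^2\dd t\dd\xi+h\mc N^2\right).
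\]

\emph{Step 2. The mass of $v$ seen by $Q$.} Let $b:=\chi_0^2a^2$ and $b_t:=b\circ\varphi_t$. Differentiating $U(-s)\Op_h(b_{t-s})U(s)$ in $s$, and using \eqref{equation:product} and \eqref{equation:commutator}, gives
\[
\|U(-t)QQ^*U(t)-\Op_h(b_t)\|\leq ChS\mc N^2\qquad(0\leq t\leq S).
\]
By the Cauchy--Schwarz inequality in $t$ and \eqref{equation:norm},
\[
\begin{split}
\|Q^*v\|^2\leq\frac1S\int_0^S\|Q^*U(t)w\|^2\dd t&\leq C\big\|\Op_h\big(\chi_0^2\langle a^2\rangle_S\big)\big\|+ChS\mc N^2\\
&\leq C\sup_Y\langle a\rangle_S+Ch^{1/2}S\mc N^2 .
\end{split}
\]
Inserting the two steps into \eqref{equation:split} gives the proposition.
\end{proof}

\section{The geodesic flow off a small set of tori}\label{section:dynamics}

We return to an analytically integrable flow. For $0<\tau<1$, let
\[
\mc C_\tau:=F(\{D\leq\tau\}),\qquad Y_\tau:=Y\setminus F^{-1}(\mc C_\tau).
\]
The set $Y_\tau$ is open and flow-invariant, and $D>\tau$ on it.

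\begin{lemma}[Polynomial growth of derivatives]\label{lemma:growth}
For each $k$, there is $C>0$ such that for all $b\in C^\infty(Y)$, $t\in\R$ and $0<\tau<1$:
\[
\|b\circ\varphi_t\|_{C^k(Y_\tau)}\leq C\left(\frac{1+|t|}\tau\right)^C\|b\|_{C^k(Y)}.
\]
\end{lemma}

\begin{proof}
For $b\in C^\infty(Y_\tau)$, let $|b|_k$ be the sum of the suprema over $Y_\tau$ of all derivatives of $b$ of order at most $k$ along the frame $(X_i,V_l)$. By \S\ref{ssection:tori}, this norm and the $C^k(Y_\tau)$ norm are equivalent up to a factor $C\tau^{-C}$.

Since $[X,V_l]$ annihilates each $F_i$, we have $[X,V_l]=\sum_ic_{li}X_i$, with $|c_{li}|_k\leq C\tau^{-C}$. Write $b_t:=b\circ\varphi_t$. Then $X_ib_t=(X_ib)_t$, and
\[
\partial_s\big((V_lb_{t-s})_s\big)=\big([X,V_l]b_{t-s}\big)_s=\sum_i(c_{li})_s(X_ib)_t .
\]
Integrating in $s$ yields
\[
V_lb_t=(V_lb)_t-\sum_i(X_ib)_t\int_0^t(c_{li})_s\dd s .
\]
We claim that $|b_t|_k\leq C((1+|t|)/\tau)^C|b|_k$ for all $b\in C^\infty(Y_\tau)$, with $C$ depending on $k$. This is clear for $k=0$. If it holds for $k$, we apply it to $X_ib$, $V_lb$ and $c_{li}$. The formulas for $X_ib_t$ and $V_lb_t$ and the Leibniz rule then give it for $k+1$.
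\end{proof}

\begin{proposition}[Polynomial non-recurrence]\label{proposition:dynamics}
Assume \eqref{equation:H}. There is $A\geq1$ with the following property. For all large $T$, there is a measurable set $E\subset\R^m$ with $|E|\leq1/T$ such that the invariant set
\[
\mc G:=\{z\in Y~:~\dist(F(z),\R^m\setminus E)\leq T^{-A}\}
\]
satisfies:
\begin{enumerate}[label=\emph{(\roman*)}]
\item $\|a\circ\varphi_t\|_{C^N}\leq T^A\|a\|_{C^N}$ for $|t|\leq T$ and all smooth $a$ supported in $\mc G$;
\item $d(\varphi_t(z),z)\geq T^{-A}$ for $1\leq|t|\leq T$ and all $z\in\mc G$.
\end{enumerate}
\end{proposition}

\begin{proof}
We set $\tau:=T^{-A_1}$ and $r:=T^{-A_2}$. The constants $A_1$, $A_2$ and $A$ will be chosen large, in this order.

\emph{Step 1. Removing nearly singular tori.} Let $E_1$ be the closed $\tau$-neighbourhood of $\mc C_\tau$. As $\tau\to0$, these sets decrease to the set of critical values of $F$. Sard's theorem and Lemma \ref{lemma:shrinking} give $|E_1|\leq C\tau^c$.

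Consider one of the families $(\T_f)_{f\in U}$ of Lemma \ref{lemma:pieces}. By Lemma \ref{lemma:angles}, the entries of $w:=(\det P)\,\omega$ are cofactors of $P$, so they belong to $\mc A(U)$. By the same lemma and \eqref{equation:H}, the direction of $w$ is not constant. Hence there are indices $i,j,l$ such that
\[
W:=w_i\partial_lw_j-w_j\partial_lw_i\not\equiv0 .
\]
By Lemma \ref{lemma:sublevel}, outside a set $E_2\subset U$ with $|E_2|\leq C\tau^c$, we have
\begin{equation}\label{equation:good}
\|P\|,\ |w|,\ |\partial_lw|\leq1/\tau,\qquad |\det P|,\ |W|\geq\tau .
\end{equation}
These bounds imply $\max(|w_i|,|w_j|)\geq\tau^2/2$, and therefore
\begin{equation}\label{equation:omega}
\|P^{-1}\|\leq C\tau^{-n},\qquad|\omega|\leq\tau^{-2},\qquad\max(|\omega_i|,|\omega_j|)\geq c\tau^{n+2}.
\end{equation}

\emph{Step 2. Removing almost periodic tori.} Let $f\in U\setminus(E_1\cup E_2)$. Suppose that $d(\varphi_t(z),z)\leq r$ for some $z\in\T_f$ and $1\leq|t|\leq T$. The smallest singular value of $dF(z)$ is at least $c\tau$, and $F$ has bounded second derivatives. So in a ball of radius $c\tau$ around $z$, the fibre $F^{-1}(f)$ is a graph of bounded slope over its tangent space. Thus $z$ and $\varphi_t(z)$ are joined in $\T_f$ by a path of length at most $Cr$. Integrating $d\theta=P^{-1}\nu$ along this path, we find $k\in\Z^n$ with
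\[
|t\omega-k|\leq Cr\tau^{-n-1}.
\]
If $A_2$ is large, \eqref{equation:omega} shows that $(k_i,k_j)\neq(0,0)$ and $|k|\leq2T\tau^{-2}$.

Let $G_k:=k_iw_j-k_jw_i\in\mc A(U)$. Since $w$ is parallel to $\omega$, we have $|G_k(f)|\leq Cr\tau^{-n-2}$. On the other hand,
\[
w_i\partial_lG_k-G_k\partial_lw_i=k_iW,\qquad w_j\partial_lG_k-G_k\partial_lw_j=k_jW,
\]
so \eqref{equation:good} gives $|G_k(f)|+|\partial_lG_k(f)|\geq\tau^2$. For $A_2$ large, it follows that
\[
|G_k(f)|\leq r^{1/2},\qquad|\partial_lG_k(f)|\geq r^{1/4}.
\]
There are at most $CT^2\tau^{-4}$ pairs $(k_i,k_j)$. By \eqref{equation:slice}, all such $f$ lie in a set $E_3$ of measure at most $CT^2\tau^{-4}r^{1/4}$.

Let $E$ be the union of $E_1$, of the sets $E_2$ and $E_3$ for the finitely many families, and of the null set in Lemma \ref{lemma:pieces}(ii). Choosing $A_1$ and then $A_2$ large gives $|E|\leq1/T$. By construction,
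\begin{equation}\label{equation:nonreturn}
d(\varphi_t(z'),z')>r\qquad\text{if }F(z')\notin E\text{ and }1\leq|t|\leq T .
\end{equation}

\emph{Step 3. Thickening.} Take $A$ so large that $2T^{-A}\leq\tau$. Since $E\supset E_1$, we have $\mc G\subset Y_\tau$, and (i) follows from Lemma \ref{lemma:growth} for $A$ large.

Let $z\in\mc G$, and choose $f'\notin E$ with $|F(z)-f'|\leq2T^{-A}$. The segment from $F(z)$ to $f'$ avoids $\mc C_\tau$. Using the fields $V_l$, lift it to a path in $Y_\tau$ from $z$ to a point $z'\in F^{-1}(f')$. This path has length at most $CT^{-A}/\tau$. By Lemma \ref{lemma:growth}, applied to the coordinate functions of the embedding, its image under $\varphi_t$ has length at most $C(T/\tau)^CT^{-A}$. Then \eqref{equation:nonreturn} gives $d(\varphi_t(z),z)\geq r/2\geq T^{-A}$ for $A$ large. This is (ii).
\end{proof}

\section{Proof of main results}\label{section:proof}

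\subsection{The power saving}

\begin{proof}[Proof of Theorem \ref{theorem:general}]
The statement about $Z_F$ is part of Lemma \ref{lemma:fibres}. Let $T$ be large, let $E$, $\mc G$ and $A$ be given by Proposition \ref{proposition:dynamics}, and let $1\leq S\leq T-1$. Fix $x\notin Z_F$. None of the constants below depends on $x$.

\emph{Step 1. Choice of the cutoff.} Let
\[
\Gamma:=\{\zeta\in S^*_xM~:~J(\zeta)\geq T^{-1/2},\ F(\zeta)\notin E\}.
\]
By the area formula and \eqref{equation:count}, the set of $\zeta\in S^*_xM$ with $J(\zeta)\geq T^{-1/2}$ and $F(\zeta)\in E$ has measure at most $N_0T^{1/2}|E|$. Together with \eqref{equation:jacobian} and the boundedness of $\kappa$, this gives
\begin{equation}\label{equation:bad}
|S^*_xM\setminus\Gamma|\leq CT^{-c}/\kappa(x).
\end{equation}
Put $\rho:=T^{-A-2}$ and $\Lambda:=\bigcup_{0\leq t\leq t_0}\varphi_t(\Gamma)$. Choose a smooth $a:Y\to[0,1]$, equal to $1$ on $\Lambda$ and supported within distance $\rho$ of $\Lambda$, with $\|a\|_{C^N}\leq C\rho^{-N}$. For $T$ large, $a$ is supported in $\mc G$. By Proposition \ref{proposition:dynamics}(i), we have $\mc N\leq T^B$ for some constant $B$.

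\emph{Step 2. An orbit spends a bounded time in the support of $a$.} Fix $z\in Y$, and suppose that $a(\varphi_t(z))\neq0$ for some $t\in[0,S]$. Then $z\in\mc G$. There are $t'\in[t-t_0,t]$ and $\zeta\in\Gamma$ with $d(\varphi_{t'}(z),\zeta)\leq C\rho$, and so $|F(z)-F(\zeta)|\leq C\rho$.

The map $F|_{S^*_xM}$ has bounded second derivatives, and its smallest singular value at $\zeta$ is at least $cT^{-1/2}$. By the inverse function theorem, it has a local inverse on a ball of radius $c/T$ around $F(\zeta)$, with Lipschitz constant $CT^{1/2}$. We thus find $\zeta'\in S^*_xM$ such that
\[
F(\zeta')=F(z),\qquad J(\zeta')\neq0,\qquad d(\varphi_{t'}(z),\zeta')\leq CT^{1/2}\rho<\tfrac12T^{-A}.
\]
By \eqref{equation:count}, at most $N_0$ points $\zeta'$ occur as $t$ varies. Two times $t'$ associated with the same $\zeta'$ differ by at most $T$, hence by less than $1$ by Proposition \ref{proposition:dynamics}(ii). So the set of $t\in[0,S]$ with $a(\varphi_t(z))\neq0$ has measure at most $2N_0$. In other words,
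\begin{equation}\label{equation:visits}
\sup_Y\langle a\rangle_S\leq2N_0/S .
\end{equation}

\emph{Step 3. Conclusion.} Proposition \ref{proposition:averages}, \eqref{equation:bad} and \eqref{equation:visits} give
\[
\Pi_{\lambda,1/S}(x)\leq C\lambda^m\left(\frac{T^{-c}}{\kappa(x)}+\frac1S+\lambda^{-1/2}T^{2B+1}\right).
\]
We take $T:=\lambda^{1/(4B+4)}$, so that the last term equals $1/T$, and $S:=\min(1/\eta,T-1)$. Since $\Pi_{\lambda,\eta}\leq\Pi_{\lambda,1/S}$, this proves \eqref{equation:general} for large $\lambda$. For bounded $\lambda$, it holds after increasing $C$.
\end{proof}

\subsection{Surfaces}
Throughout this subsection, $n=2$ and the flow is analytically integrable and not periodic. Note that $x\in Z_F$ if and only if $F$ is constant on $S^*_xM$.

\subsubsection{The exceptional set}

\begin{lemma}\label{lemma:focal}
The set $Z_F$ is finite and equals the set of self-focal points. It is empty if $\pi_1(M)$ is infinite.
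\end{lemma}

\begin{proof}
Any two points of $Z_F$ are joined by a geodesic, so $F$ takes a single value $f_0$ above $Z_F$. If $Z_F$ were infinite, it would contain an analytic arc. The geodesics transverse to this arc fill an open subset of $Y$, on which $F$ would be constant. Hence $Z_F$ is finite.

Let $x\in Z_F$ and $y\notin Z_F$. By Serre's theorem \cite{Ser51}, there are infinitely many geodesic segments from $x$ to $y$. Their final covectors lie in the finite set $S^*_yM\cap F^{-1}(f_0)$. So two of them have the same final covector, and the longer one passes through $x$ a second time. Thus $M\setminus Z_F$ is covered by geodesics which leave $x$ and return to it, and there must be uncountably many of these. As in \cite{SZ02}, the analytic set $\{v\in T_xM\setminus0:\exp_xv=x\}$ then contains an arc. By the Gauss lemma, $|v|$ is constant along this arc. By analyticity, the set contains a whole circle centred at $0$, so $x$ is self-focal.

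Conversely, suppose that $x\notin Z_F$ is self-focal, with return time $\ell$. The level sets of $F|_{S^*_xM}$ have bounded cardinality, and $\varphi_\ell$ permutes each of them. So $\varphi_{q\ell}$ is the identity on $S^*_xM$ for some $q\geq1$. It is then the identity on every regular torus meeting $S^*_xM$. These tori cover a nonempty open set, so $\varphi_{q\ell}=\mathrm{id}$ by analyticity, which is excluded.

Finally, let $x$ be self-focal. In the universal cover, all the geodesics issued from a lift of $x$ meet at a single point at time $\ell$. None of them is minimizing beyond that time, so the cover is compact.
\end{proof}

\subsubsection{The frequencies are not constant}

\begin{proposition}\label{proposition:twist}
Condition \eqref{equation:H} holds.
\end{proposition}

\begin{proof}
Suppose that $\omega$ is constant on an open family of regular tori. If $\omega_1$ and $\omega_2$ are rationally dependent, then some $\varphi_\ell$ with $\ell>0$ is the identity on an open set, hence on $Y$. So $\omega$ has irrational slope. We will show that the flow then has at most two closed orbits. This is a contradiction, since every closed surface carries infinitely many closed geodesics (see \cite{Ban93,Fra92} for the sphere).

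\emph{Step 1. Singular points.} Let $\Sigma$ be the set of $z\in Y$ near which $F-F(z)$ is \emph{not} of the form $\pm G^k$, with $k\geq1$, $G$ analytic and $dG(z)\neq0$. This set is closed and invariant, and it lies in the finitely many critical levels of $F$.

Partition such a level $F^{-1}(f)$ into finitely many subanalytic analytic submanifolds, on each of which $F-f$ vanishes to constant order. Near a point of a two-dimensional piece with local equation $G$, write $F-f=uG^k$ with $u$ not divisible by $G$. As the order is constant, $u$ does not vanish at this point, and so the point is not in $\Sigma$. Therefore $\Sigma$ has finite length, and every orbit in $\Sigma$ is closed.

\emph{Step 2. Continuation of the family.} Call \emph{leaf} a connected component of a level set of $F$. Let $\Omega$ be the union of all open sets diffeomorphic to $\T^2\times(-1,1)$ in such a way that the tori $\T^2\times\{s\}$ are leaves, and the flow is $(\theta,s)\mapsto(\theta+t\omega,s)$ for a constant $\omega$ of irrational slope. By assumption, $\Omega\neq\emptyset$. We claim that a leaf $L$ which avoids $\Sigma$ and meets $\overline\Omega$ is contained in $\Omega$.

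Such a leaf is a closed analytic surface, along which $F-F(L)$ vanishes to a constant order $k$. Suppose that $L$ is two-sided. Then $G:=\pm|F-F(L)|^{1/k}$, with the sign given by the side, is an invariant analytic submersion near $L$. The Liouville--Arnold theorem for $G$ gives coordinates near $L$ in which the flow is $\theta\mapsto\theta+t\omega(G)$, with $\omega$ analytic. Since this neighbourhood meets $\Omega$, the function $\omega$ is constant, with irrational slope, on a subinterval. So it is constant, and $L\subset\Omega$.

If $L$ were one-sided, we could apply this argument on the double cover of a tubular neighbourhood. The deck transformation would commute with a minimal linear flow on the torus covering $L$, so it would be a translation. Then $L$ would be orientable. As $Y$ is orientable, $L$ would be two-sided after all. This proves the claim.

\emph{Step 3. Coordinates on a component.} Let $\Omega_0$ be a connected component of $\Omega$. The transition maps between the charts above have the form $\theta\mapsto R\theta+\theta_0(s)$ with $R\in\mathrm{GL}_2(\Z)$, so $\Omega_0$ is a bundle of affine tori over a connected $1$-manifold. If the base is a circle, then $\Omega_0=Y$ and there is no closed orbit. Otherwise $\Omega_0\simeq\T^2\times\R$, with leaves $\T_s:=\T^2\times\{s\}$ and flow $\theta\mapsto\theta+t\omega$.

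The form $\alpha$ is invariant under the flow, hence under all translations in $\theta$. So its restriction to $\T_s$ is $I(s)\cdot d\theta$, with $I(s)\cdot\omega=1$. Put
\[
\omega^\perp:=(\omega_2,-\omega_1),\qquad\beta:=\omega^\perp\cdot d\theta .
\]
Then $I(s)=I(0)+p(s)\omega^\perp$ for some function $p$, and $|\alpha\wedge d\alpha|=|p'(s)|\dd\theta\dd s$. As $Y$ has finite volume, $p$ is bounded. The vectors $I(s)$ and $\omega^\perp$ are therefore bounded, and their determinant is $\pm1$. Consequently:
\begin{equation}\label{equation:bounded}
\text{on $\T_s$, the forms $d\theta_1,d\theta_2$ are combinations of $\alpha,\beta$ with coefficients bounded in $s$.}
\end{equation}

\emph{Step 4. Each end accumulates on a closed orbit.} Let $\mc L$ be the set of limit points of the tori $\T_s$ as $s\to+\infty$. It is compact, nonempty, invariant, and disjoint from $\Omega$. Let $L$ be a leaf meeting $\mc L$. Near a point $z\in(L\cap\mc L)\setminus\Sigma$, the level sets of the function $G$ of Step 1 are discs, each contained in one leaf. Those contained in tori $\T_s$ with $s\to+\infty$ accumulate on the whole disc through $z$. So $\mc L$ contains a neighbourhood of $z$ in $L$.

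If $\mc L$ avoided $\Sigma$, then $L\cap\mc L$ would be open and closed in $L$. We would get $L\subset\mc L$, and then $L\subset\Omega$ by Step 2, which is absurd. Hence $\mc L$ contains a closed orbit $\gamma_+$.

\emph{Step 5. The tori collapse onto this orbit.} We show that every neighbourhood of $\gamma_+$ contains a torus $\T_s$ with $s>0$. Let $B$ be a small disc in an analytic chart, transverse to $X$ and centred at a point $z_0\in\gamma_+$. Choose $\eps>0$ such that the flow embeds $[0,\eps]\times B$ in $Y$. Let $B_\rho\subset B$ be the concentric disc of radius $\rho$. The function $F$ is not constant on any open subset of $B$. By (F2), there is $N_1$ such that all the sets $B_\rho\cap F^{-1}(f)$ have at most $N_1$ components and length at most $N_1$.

Fix $\rho$. Since $z_0\in\mc L$, there is $s>0$ such that some orbit in $\T_s$ follows $\gamma_+$ closely enough to cross $B_\rho$ at least $N_1+1$ times within a time $t_1$. Here $t_1$ depends only on $N_1$ and the period of $\gamma_+$. The crossing points are distinct, because $\T_s$ contains no closed orbit. So two of them are joined by an embedded smooth arc $\sigma\subset B_\rho\cap\T_s$, of length at most $N_1$.

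This arc is transverse to $X$, so $\beta$ does not vanish along it. Let $b:=|\int_\sigma\beta|>0$. Flowing $\sigma$ for time $\eps$ sweeps out an embedded strip in $\T_s$ of area $\eps b$ in the coordinates $\theta$. Thus $b\leq1/\eps$. Closing $\sigma$ by the orbit segment between its endpoints gives a loop, whose class $k\in\Z^2$ satisfies
\[
|\omega^\perp\cdot k|=b\leq1/\eps,\qquad|I(s)\cdot k|\leq t_1+CN_1 .
\]
By \eqref{equation:bounded}, $k$ lies in a finite set which does not depend on $\rho$ or $s$. As $b>0$, it follows that $b\geq b_0$ for some constant $b_0>0$.

By \eqref{equation:bounded} again, $\sigma$ has bounded length in the coordinates $\theta$. Its lift to $\R^2$ is therefore a graph of bounded height over a segment orthogonal to $\omega$, of length at least $b_0/|\omega|$. The linear flow with frequency $\omega$ is minimal, so it spreads such a segment over all of $\T^2$ in bounded time. Hence
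\[
\T_s\subset\bigcup_{|t|\leq t_2}\varphi_t(B_\rho),
\]
with $t_2$ independent of $\rho$. As $\rho\to0$, the right-hand side shrinks to $\gamma_+$.

\emph{Step 6. Counting closed orbits.} The end $s\to-\infty$ yields in the same way a closed orbit $\gamma_-$. Suppose that $\gamma$ is a closed orbit other than $\gamma_\pm$. Since $Y$ is a connected $3$-manifold, we can join $\T_0$ to $\gamma$ by a path avoiding $\gamma_+\cup\gamma_-$. By Step 5, there are $s_-<0<s_+$ such that this path avoids $\T_{s_-}$ and $\T_{s_+}$. It must then stay in the compact region $\T^2\times[s_-,s_+]$, which is invariant and contains no closed orbit. So $\gamma$ does not exist.
\end{proof}

\subsubsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{theorem:surfaces}]
Lemma \ref{lemma:focal} gives $Z=Z_F$ and the assertions about $Z$. By Proposition \ref{proposition:twist}, Theorem \ref{theorem:general} applies. The function $\kappa$ is continuous and subanalytic, with zero set $Z$. The {\L}ojasiewicz inequality \cite{DM96} gives $\kappa(x)\geq c\,d(x,Z)^A$ for some $A>0$, and \eqref{equation:surfaces} follows from \eqref{equation:general}.
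\end{proof}

\subsection{Liouville metrics}\label{ssection:liouville}

\begin{proof}[Proof of the second assertion of Corollary \ref{corollary:lp}]
The functions $K_i:=\xi_i^2-U_i(x_i)$ Poisson commute, and $Y=\{K_1+\dots+K_n=0\}$. Let $F_i:=K_i|_Y$ for $i\leq m$. On $Y$, the Hamiltonian field of $K_1+\dots+K_n$ is a nonzero multiple of $X$. The Hamiltonian field of the homogeneous extension of $F_i$ differs from that of $K_i$ by a multiple of $X$. Hence the flow is analytically integrable. Moreover, $J(x,\xi)\neq0$ when all the $\xi_i$ are nonzero, so $Z_F=\emptyset$.

It remains to check \eqref{equation:H}. The flow is not periodic, since the last paragraph of the proof of Lemma \ref{lemma:focal} shows that a torus has no self-focal point. So Proposition \ref{proposition:twist} settles the case $n=2$.

Let $n\geq3$. A regular torus is a product of ovals $\{\xi_i^2=U_i(x_i)+f_i\}$, where $f_n:=-(f_1+\dots+f_m)$. The action $I_i=\oint\xi_i\dd x_i$ depends only on $f_i$, and $I_i'=\oint\dd x_i/(2\xi_i)\neq0$. By Lemma \ref{lemma:angles}, the number $\omega_iI_i'(f_i)$ is independent of $i$, and it is nonzero because $\omega\neq0$. As $f_1$ and $f_2$ vary independently, a locally constant $\omega$ would force $I_1'$ to be locally constant.

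This is impossible. On noncontractible ovals, $|I_1'|$ is strictly decreasing in $f_1$. On contractible ovals, it continues analytically as $f_1$ increases, until a turning point reaches a critical point of $U_1$, and there it tends to infinity.
\end{proof}

\end{document}
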